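\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,scale={0.74,0.78}]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Hydrodynamic limit of attractive growth models]{Ergodic BSDEs and hydrodynamic limit of attractive growth models in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper deals with the macroscopic behaviour of a random interface over $\Z^d$ driven by Poisson noise. We regard it as a two scale system, in which the rescaled height is ``slow'' and the field of increments is ``fast''. The updates are only required to be local, bounded and order preserving. By means of ergodic backward stochastic differential equations (BSDEs) we prove that, in every dimension, the rescaled height converges at rate $\varepsilon^{1/4}|\log\varepsilon|$ to the viscosity solution of a deterministic Hamilton--Jacobi equation. This settles the problem left open in \cite{Rez2}, where for $d\ge2$ only limit points, with a possibly random Hamiltonian, were obtained. As an application we prove that biased monotone surfaces in a cube exhibit cutoff at a time proportional to the side, in every dimension and for every bias.
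\end{abstract}
\maketitle

\noindent\textbf{Keywords:} Random interfaces. Poisson random measures. Two scale systems. Ergodic BSDEs. Hydrodynamic limit. Cutoff.

\smallskip
\noindent\textbf{AMS 2020:} 60K35, 82C22, 35F21, 60J27.

\section{Introduction}

Random growth models describe the boundary of a crystal, or the wall between two phases, through local random moves. A basic question about them is whether the interface, seen on large scales, follows a deterministic law of motion. We refer to \cite{Ton} for a survey.

We consider height functions $\eta_t:\Z^d\to\Z$ evolving according to
\begin{equation}\label{intro}
d\eta_t=\sum_{x\in\Z^d}\int_W\big[\Phi_{x,w}(\eta_{t-})-\eta_{t-}\big]\,N(dt,x,dw).
\end{equation}
Here $N$ is a Poisson random measure, and $\Phi_{x,w}$ changes the heights near $x$ by a bounded amount, which depends on the increments near $x$. The system is \emph{attractive}, meaning that the maps $\Phi_{x,w}$ preserve the pointwise order. In the main example the increments obey hard constraints, and each height goes up or down by one, at two given rates, whenever the constraints allow it. We want to determine the limit as $\varepsilon\to0$ of
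\begin{equation}\label{ueps}
u^\varepsilon(t,y)=\varepsilon\,\eta_{t/\varepsilon}(\lfloor y/\varepsilon\rfloor).
\end{equation}

For $d=1$ the increments form a conservative particle system, and the problem has a long history, see \cite{Rost}, \cite{Rez2}, \cite{BGRS}.

For $d\ge2$, as far as we know, convergence has been proved in two situations. The first is that of models which commute with pointwise maxima, or with pointwise minima. A subadditive ergodic theorem then applies and gives a convex or concave Hamiltonian, see \cite{Sep}, \cite{Rez1}. In the main example this forces one of the two rates to vanish. The second is that of special models whose stationary measures are explicit, see \cite{Zhang}, \cite{LT}. The main example with two positive rates was studied by Rezakhanlou \cite{Rez2}. He proved convergence for $d=1$. For $d\ge2$ he showed that every limit point solves a Hamilton--Jacobi equation, whose Hamiltonian might be random and might depend on the subsequence.

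Our main result, Theorem \ref{T:main}, removes both possibilities, for the whole class \eqref{intro}. There is a deterministic Lipschitz function $\lambda$ such that $u^\varepsilon$ converges to the viscosity solution of
\[
\partial_tu=\lambda(\nabla u),
\]
with an error $O(\varepsilon^{1/4}|\log\varepsilon|)$. No convexity and no information on the stationary measures are needed, and the interface may be confined between a floor and a ceiling.

One step of the proof uses an ergodic BSDE with a frozen parameter, a tool by which Bandini, Guatteri and Tessitore \cite{BGT}, after \cite{GT}, identify the limit of two scale control problems with jumps. They freeze the slow variable and the gradient component of the limit solution on a time grid. On each interval they account for the fast motion by an ergodic BSDE, whose boundary terms turn out to be negligible. This last step uses the dissipativity of the fast equation twice: to bound the solution of the ergodic BSDE linearly in the fast variable, and to bound the fast variable itself.

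In our setting the frozen parameter is the slope, and the fast variable is the deviation of the interface from a plane. Its dynamics is not dissipative. It is however nonexpansive in the supremum norm, and this gives the first bound on a torus, uniformly in its size. The analogue of the second bound is an estimate of order $\sqrt t$, up to logarithms, which is still enough. Our comparison argument uses order preservation, whereas \cite{BGT} uses a Girsanov transformation.

Two further ideas are borrowed. Martingale concentration in the style of Kesten \cite{Kes} has been used to construct planar velocities without convexity for two dimensional solidification automata in \cite{GG}, for Hamilton--Jacobi equations in \cite{AC}, \cite{DSZ}, and for games in \cite{GZ}. Lemma \ref{L:conc} is an estimate of this kind; see also \cite{LaTa} for monotone surfaces in equilibrium. The passage from planes to general profiles adapts the error analysis of monotone schemes in \cite{CL}.

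We then apply the result to the single flip dynamics of monotone surfaces in a cube of side $n$ in $\Z^{D}$, $D=d+1$, with a bias on the volume. For $D=2$ this is the asymmetric exclusion process, whose cutoff was proved in \cite{LL}. For $D\ge3$ the mixing time was known to be of order $n$ when the ratio of the rates exceeds $D^2$, see \cite{GPR}. For $D=3$ and arbitrary bias it was known to be of order $n$ up to logarithmic factors, see \cite{CMT}. Theorem \ref{T:cutoff} shows that it is asymptotic to $t_*n$, with cutoff, for all $D$ and all biases.

Section 2 fixes the notation, and Section 3 collects the estimates on the forward system. In Section 4 we solve the ergodic BSDE and prove the convergence theorem. Section 5 treats the mixing problem. The Appendix recalls what we use about viscosity solutions.

\section{Notation}

We write $\N=\{0,1,\dots\}$, $|\cdot|$ for the Euclidean norm, $e_1,\dots,e_d$ for the canonical basis and $\mathbf 1=\sum_ie_i$. We set $B(x,R)=\{y\in\Z^d:|y-x|_\infty\le R\}$ and $\Lambda_\ell=[-\ell/2,\ell/2)^d\cap\Z^d$. Vectors and functions are ordered componentwise. The supremum norm of a function is $\|\cdot\|$, and $1_F$ is the indicator of a set $F$. For $p\in\R^d$, the discrete plane of slope $p$ is $\pi^p(x)=\lfloor p\cdot x\rfloor$.

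We are given a finite measure space $(W,\mathcal W,\nu)$ and a Poisson random measure $N$ on $\R_+\times\Z^d\times W$, whose intensity is the product of Lebesgue measure, counting measure and $\nu$. Its compensated measure is $\tilde N$ and its filtration is $(\mathcal F_t)$.

The letter $C$ denotes constants that may change from one occurrence to the next. Unless otherwise stated they depend only on the data of the model.

\section{The forward system}

Fix integers $r,m\ge1$, a possibly empty set $E\subset B(0,r)\setminus\{0\}$ and a function $\gamma:E\to\Z$. The sets of configurations and of slopes are
\begin{align*}
\Gamma&=\{\eta:\Z^d\to\Z\ :\ \eta(x+e)-\eta(x)\le\gamma(e)\ \text{ for all }x\in\Z^d,\ e\in E\},\\
P&=\{p\in\R^d\ :\ p\cdot e\le\gamma(e)\ \text{ for all }e\in E\}.
\end{align*}
The set $\Gamma$ is stable under $\wedge$, $\vee$, translations and addition of integers. We call $g:\R^d\to\R$ \emph{admissible} if it is Lipschitz and $g(y+se)-g(y)\le s\gamma(e)$ for all $y\in\R^d$, $s\ge0$, $e\in E$. In that case $\lfloor g\rfloor\in\Gamma$. In particular $\pi^p\in\Gamma$ for $p\in P$.

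The dynamics is specified by maps $\Phi_w:\Gamma\to\Gamma$, $w\in W$. The following assumptions are in force throughout.

\medskip
\noindent\textbf{(H$\Gamma$)} $P$ has non-empty interior.

\medskip
\noindent\textbf{(H$\Phi$)}
\begin{itemize}
\item[a)] $\Phi_w(\eta)-\eta$ vanishes outside $B(0,r)$ and is bounded by $m$ in absolute value. It is a measurable function of $w$ and of the differences $\eta(y)-\eta(0)$, $y\in B(0,r)$.
\item[b)] If $\eta\le\zeta$, then $\Phi_w(\eta)\le\Phi_w(\zeta)$.
\end{itemize}

\medskip
We denote by $\Phi_{x,w}$ the same update centred at $x$. Given obstacles $b^-\le b^+$ in $\Gamma$, we set
\[
\Psi_{x,w}(\eta)=(\Phi_{x,w}(\eta)\vee b^-)\wedge b^+
\]
and consider, for $\eta_0\in\Gamma$ with $b^-\le\eta_0\le b^+$,
\begin{equation}\label{SDE}
d\eta_t=\sum_{x\in\Z^d}\int_W\big[\Psi_{x,w}(\eta_{t-})-\eta_{t-}\big]\,N(dt,x,dw).
\end{equation}
The choices $b^-\equiv-\infty$ and $b^+\equiv+\infty$ are allowed. When both are made we recover \eqref{intro}, and the solution is called \emph{free}. The free solution starting from $\pi^p$ is denoted by $\eta^p$.

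\begin{remark}\label{R:ex}
The model of \cite{Rez2} with local constraints is obtained with $W=\{+,-\}$, setting $\Phi_\pm(\eta)=\eta\pm1_{\{0\}}$ if this belongs to $\Gamma$, and $\Phi_\pm(\eta)=\eta$ otherwise. To check b) for $\Phi_+$, the only case to consider is $\eta\le\zeta$, $\eta(0)=\zeta(0)$, $\eta+1_{\{0\}}\in\Gamma$. Then $\zeta+1_{\{0\}}=\zeta\vee(\eta+1_{\{0\}})\in\Gamma$. The map $\Phi_-$ is treated symmetrically.

With $E=\emptyset$ and $W=\{+,-\}\times[0,c]$ one obtains every dynamics in which $\eta(0)$ goes up (resp.\ down) by one at a rate bounded by $c$ and nondecreasing (resp.\ nonincreasing) in the differences $\eta(y)-\eta(0)$, $y\in B(0,r)$. This includes the Metropolis dynamics of the solid-on-solid and discrete Gaussian models in an external field.
\end{remark}

We also need periodic interfaces. For an integer $\ell>4r$ and $p\in P_\ell:=P\cap\ell^{-1}\Z^d$, let
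\[
\Gamma_{\ell,p}=\{\eta\in\Gamma\ :\ \eta(x+\ell z)=\eta(x)+\ell\,p\cdot z\ \text{ for all }x,z\in\Z^d\}.
\]
Let $\Phi^\ell_{x,w}$ perform simultaneously the updates $\Phi_{x+\ell z,w}$, $z\in\Z^d$. These do not interact since $\ell>4r$. A \emph{periodic solution} applies $\Phi^\ell_{x,w}$ at each atom $(t,x,w)$ of $N$ with $x\in\Lambda_\ell$. It is a Markov chain with bounded rates on the countable set $\Gamma_{\ell,p}$, and we regard it as a free solution driven by the periodized noise. The one starting from $\pi^p$ is denoted by $\eta^{\ell,p}$.

\subsection{Well-posedness and a priori estimates}
Set $A=1\vee\big(\nu(W)(4r+1)^d\big)$. The number $J_x(s,t)$ of atoms of the driving noise in $(s,t]\times B(x,r)\times W$ is a Poisson variable with mean at most $A(t-s)$.

Let $x\in\Z^d$, $s\ge0$, and let $\tau\ge1$ be an integer. A \emph{chain} of length $k$ for $(x,s,\tau)$ is a sequence of atoms $(t_i,x_i,w_i)$ of $N$ with
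\[
s+\tau\ge t_1>\dots>t_k>s,\qquad |x_1-x|_\infty\le r,\qquad|x_{i+1}-x_i|_\infty\le2r.
\]
The expected number of such chains is at most $(A\tau)^k/k!\le(3A\tau/k)^k$. Fix an integer $c_*\ge9A$ and put $c_0=2rc_*$. The event $G(x,s,\tau)$ that there is no chain of length $c_*\tau$ then satisfies
\begin{equation}\label{G}
\P(G(x,s,\tau))\ge1-\exp(-\tau).
\end{equation}

\begin{lemma}\label{L:wp}
Equation \eqref{SDE} has a unique solution. It is nondecreasing in $(\eta_0,b^-,b^+)$, and
\begin{equation}\label{jumps}
|\eta_t(x)-\eta_s(x)|\le mJ_x(s,t).
\end{equation}
Two solutions with the same obstacles satisfy $\|\eta_t-\zeta_t\|\le\|\eta_0-\zeta_0\|$. The free evolution commutes with the addition of integers. The same properties hold for periodic solutions.
\end{lemma}

\begin{proof}
This is the usual graphical construction. Almost surely, for all $x$ and $\tau$, finitely many atoms belong to a chain for $(x,0,\tau)$, and no other atom can affect the height at $x$ before time $\tau$. On any finite set of sites the solution is therefore given by a finite composition of updates. Each update has the stated properties. For the bound on the norm, note that $\eta\le\zeta+j$ with $j\in\N$ implies $\Phi_{x,w}(\eta)\le\Phi_{x,w}(\zeta)+j$.
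\end{proof}

\begin{lemma}\label{L:comp}
Let $R=c_0\tau$. Let $\eta$ be a solution and $\zeta$ a free solution, either of them possibly periodic, whose noises agree with $N$ on $B(x,R)$. On the event $G(x,s,\tau)$ the following holds. If $\eta_s\le\zeta_s$ on $B(x,R)$, and $\zeta_t\ge b^-$ on $B(x,R)$ for all $t\in[s,s+\tau]$, then $\eta_{s+\tau}(x)\le\zeta_{s+\tau}(x)$. The same is true with the three inequalities reversed and $b^+$ in place of $b^-$.
\end{lemma}

\begin{proof}
Call a site \emph{bad} at a given time if $\eta>\zeta$ there. If $\eta\le\zeta$ on $B(x',r)$, then on this box $\Phi_{x',w}(\eta)=\Phi_{x',w}(\eta\wedge\zeta)\le\Phi_{x',w}(\zeta)$. Since $\zeta_t\ge b^-$, a site $y\in B(x,R-2r)$ can thus become bad only at an atom $(t,x',w)$ such that $|x'-y|_\infty\le r$ and $B(x',r)$ contains a bad site just before $t$.

Suppose that $y_0=x$ is bad at time $s+\tau$. No site of $B(x,R)$ is bad at time $s$. Going back to the last time at which $y_i$ became bad, we find an atom $(t_{i+1},x_{i+1},w_{i+1})$ and a site $y_{i+1}\in B(x_{i+1},r)$ which is bad just before $t_{i+1}$. As $|y_i-x|_\infty\le2ri$, this step can be made for all $i<c_*\tau$. It produces a chain of length $c_*\tau$, which is a contradiction. The second statement is symmetric.
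\end{proof}

The next estimate is analogous to the moment bound on the fast variable that dissipativity provides in \cite{BGT}.

\begin{lemma}\label{L:conc}
Let $\eta$ be a periodic solution of period $\ell$, or a solution whose obstacles coincide outside a cube of side $\ell\ge2$. If $\eta_0$ is deterministic, then for all $x$ and all integers $t\ge1$
\[
\E\exp\Big(\frac{|\eta_t(x)-\E\eta_t(x)|}{C\sqrt t\,\log\ell}\Big)\le6.
\]
\end{lemma}

\begin{proof}
By the Markov property and Lemma \ref{L:wp}, $\E[\eta_t(x)|\mathcal F_k]=f_k(\eta_k)$ with $f_k$ $1$-Lipschitz for $\|\cdot\|$. The increments of this martingale are
\[
D_k=V_k-\E[V_k|\mathcal F_{k-1}],\qquad V_k=f_k(\eta_k)-f_k(\eta_{k-1}),\qquad k=1,\dots,t.
\]
By \eqref{jumps}, $|V_k|\le mM_k$, where $M_k$ is the maximum of $J_y(k-1,k)$ over a cube of side $\ell$. The variable $M_k$ is independent of $\mathcal F_{k-1}$, and $\exp(\E M_k)\le\E\exp(M_k)\le\ell^d\exp(2A)$. Since $|D_k|\le m(M_k+\E M_k)$, Jensen's inequality gives $\E[\exp(|D_k|/a)|\mathcal F_{k-1}]\le2$ with $a=C\log\ell$. For $|\theta|a\le1$, expanding the exponential,
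\[
\E[\exp(\theta D_k)|\mathcal F_{k-1}]\le1+\theta^2a^2\,\E[\exp(|D_k|/a)-1|\mathcal F_{k-1}]\le1+\theta^2a^2.
\]
Take $\theta=\pm1/(a\sqrt t)$ and iterate over $k$. The claim follows from $2(1+1/t)^t\le6$.
\end{proof}

\section{Limit equation and convergence of the rescaled interface}

\subsection{The ergodic BSDE with frozen slope}
Fix $\ell>4r$ and $p\in P_\ell$. For $\eta\in\Gamma_{\ell,p}$, let $\langle\eta\rangle$ be the mean and $\osc\eta$ the oscillation of the periodic function $x\mapsto\eta(x)-p\cdot x$. The generator of the periodic dynamics is
\[
\mathcal LF(\eta)=\sum_{x\in\Lambda_\ell}\int_W\big[F(\Phi^\ell_{x,w}(\eta))-F(\eta)\big]\nu(dw).
\]
Let $\psi=\mathcal L\langle\cdot\rangle$ be the instantaneous mean velocity. We consider the ergodic BSDE
\begin{equation}\label{EBSDE}
Y_t=Y_T+\int_t^T\big[\psi(\eta^{\ell,p}_s)-\lambda_\ell(p)\big]ds-\sum_{x\in\Lambda_\ell}\int_t^T\!\!\int_W\Theta_s(x,w)\,\tilde N(ds,x,dw),
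\end{equation}
for $0\le t\le T<\infty$, in the unknowns $(Y,\Theta,\lambda_\ell(p))$.

\begin{theorem}\label{T:erg}
There exist a number $\lambda_\ell(p)\in[-mA,mA]$ and a function $\bar v:\Gamma_{\ell,p}\to\R$, depending only on the increments, such that:
\begin{enumerate}
\item $|\bar v(\eta)|\le1+\osc\eta$ for all $\eta\in\Gamma_{\ell,p}$;
\item equation \eqref{EBSDE} is satisfied by $\lambda_\ell(p)$ together with
\[
Y_t=\bar v(\eta^{\ell,p}_t),\qquad\Theta_t(x,w)=\bar v(\Phi^\ell_{x,w}(\eta^{\ell,p}_{t-}))-\bar v(\eta^{\ell,p}_{t-});
\]
\item for all integers $t\ge1$,
\begin{equation}\label{torus}
|\E\eta^{\ell,p}_t(0)-t\lambda_\ell(p)|\le C\sqrt t\,\log^2\ell .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
We use a vanishing discount, as in \cite{FHT}. For $\alpha\in(0,1)$ set
\[
F_\alpha(\eta)=\alpha\int_0^\infty\exp(-\alpha t)\,\E\big[\langle\eta_t\rangle\,\big|\,\eta_0=\eta\big]\,dt,
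\]
so that $\mathcal LF_\alpha=\alpha F_\alpha-\alpha\langle\cdot\rangle$. By Lemma \ref{L:wp}, $F_\alpha$ is nondecreasing and $F_\alpha(\eta+1)=F_\alpha(\eta)+1$. Hence it is $1$-Lipschitz. By \eqref{jumps}, $|\alpha F_\alpha(\pi^p)|\le\alpha+mA$. Along a sequence $\alpha\to0$ we therefore have $\alpha F_\alpha(\pi^p)\to\lambda_\ell(p)$ and $F_\alpha-F_\alpha(\pi^p)\to F$ pointwise. Dominated convergence gives $\mathcal LF=\lambda_\ell(p)$.

The function $F$ is nondecreasing, commutes with the addition of integers, and vanishes at $\pi^p$. Consequently
\begin{equation}\label{Fbound}
\min_x\,(\eta(x)-p\cdot x)\le F(\eta)\le1+\max_x\,(\eta(x)-p\cdot x).
\end{equation}
Thus $\bar v=F-\langle\cdot\rangle$ satisfies (1). Moreover $\mathcal L\bar v+\psi=\lambda_\ell(p)$, and It\^o's formula gives (2), with $|\Theta|\le2m$.

Write $\eta=\eta^{\ell,p}$. Taking expectations in \eqref{EBSDE}, and using $\E\int_0^t\psi(\eta_s)ds=\E\langle\eta_t\rangle-\langle\eta_0\rangle$, we obtain
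\begin{equation}\label{meanF}
t\lambda_\ell(p)=\E F(\eta_t).
\end{equation}
Now $0\le\pi^p(x+\cdot)-\pi^p(x)-\pi^p\le1$. Translation invariance and monotonicity then give $|\E\eta_t(x)-p\cdot x-\E\eta_t(0)|\le1$ for every $x$. By Lemma \ref{L:conc} and Jensen's inequality,
\[
\E\max_{x\in\Lambda_\ell}|\eta_t(x)-p\cdot x-\E\eta_t(0)|\le1+C\sqrt t\,\log\ell\,\log(6\ell^d).
\]
Together with \eqref{Fbound} and \eqref{meanF}, this proves \eqref{torus}.
\end{proof}

The same constant $\lambda_\ell(p)$ appears in \eqref{torus} at all times, while the period is not felt before a time of order $\ell$. This allows us to remove the period.

\begin{proposition}\label{P:plane}
There exist a Lipschitz function $\lambda:P\to[-mA,mA]$ and constants $C,\tau_0$ such that
\begin{equation}\label{lambdaell}
|\lambda_\ell(p)-\lambda(p)|\le C\ell^{-1/2}\log^2\ell,\qquad p\in P_\ell,
\end{equation}
and, for all $p\in P$, all integers $\tau\ge\tau_0$ and all $s\ge\log\tau$,
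\begin{equation}\label{plane}
\P\big(|\eta^p_\tau(0)-\tau\lambda(p)|>Cs\sqrt\tau\log\tau\big)\le6\exp(-s)+\exp(-\tau).
\end{equation}
\end{proposition}

\begin{proof}
For large $\ell$, every $p\in P$ is within distance $C/\ell$ of some $p_\ell\in P_\ell$. Indeed, the polyhedron $P$ is the sum of a polytope and a cone, and we write $p=p'+p''$ accordingly. By \textbf{(H$\Gamma$)}, $P$ contains a ball with some centre $p_0$ and radius $r_0>0$. For $\theta\in(0,1)$ it then contains the ball with centre $(1-\theta)p'+\theta p_0+p''$ and radius $\theta r_0$. This ball meets $\ell^{-1}\Z^d$ when $\theta=\sqrt d/(r_0\ell)$. If $p\in P_\ell$ we take $p_\ell=p$.

For integers $t\ge1$ put $a_t(p)=\E\eta^p_t(0)$. On $B(0,c_0t)$ we have $|\pi^p-\pi^{q}|\le Ct|p-q|+1$. By Lemma \ref{L:comp}, on $G(0,0,t)$,
\begin{equation}\label{couple}
|\eta^p_t(0)-\eta^{q}_t(0)|\le Ct|p-q|+1,\qquad|\eta^p_t(0)-\eta^{\ell,p_\ell}_t(0)|\le C,
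\end{equation}
for $p,q\in P$ and all large $\ell\ge3c_0t$. Outside this event both differences are at most $2mJ_0(0,t)$. By \eqref{G} and the Cauchy--Schwarz inequality, this contributes a bounded amount to their expectations. Recalling \eqref{torus}, we get
\begin{equation}\label{at}
|a_t(p)-a_t(q)|\le Ct|p-q|+C,\qquad|a_t(p)-t\lambda_\ell(p_\ell)|\le C\sqrt t\,\log^2\ell .
\end{equation}

Use the second inequality at two times $t\le t'\le2t$, with $\ell=6c_0t$. For large $t$ it gives
\[
\Big|\frac{a_t(p)}t-\frac{a_{t'}(p)}{t'}\Big|\le C\,t^{-1/2}\log^2t.
\]
The right-hand side is summable along $t,2t,4t,\dots$. Hence $a_t(p)/t$ has a limit $\lambda(p)$, and
\[
|a_t(p)-t\lambda(p)|\le C\sqrt t\,\log^2t.
\]
The first inequality in \eqref{at} shows that $\lambda$ is Lipschitz. The second, with $t=\lfloor\ell/(3c_0)\rfloor$, gives $|\lambda_\ell(p_\ell)-\lambda(p)|\le C\ell^{-1/2}\log^2\ell$ for large $\ell$, and \eqref{lambdaell} follows.

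Finally take $\ell=3c_0\tau$. By the last bound, \eqref{couple} and \eqref{torus}, on $G(0,0,\tau)$
\[
|\eta^p_\tau(0)-\tau\lambda(p)|\le|\eta^{\ell,p_\ell}_\tau(0)-\E\eta^{\ell,p_\ell}_\tau(0)|+C\sqrt\tau\log^2\tau .
\]
Lemma \ref{L:conc} and \eqref{G} now yield \eqref{plane}.
\end{proof}

\subsection{Main convergence result}
We extend $\lambda$ to $\R^d$ by composing it with the projection onto $P$, and set $M=mA$. Let $h^-\le g\le h^+$ be admissible and $K$-Lipschitz, where $h^-\equiv-\infty$ and $h^+\equiv+\infty$ are also allowed. The limit equation is
\begin{equation}\label{HJ}
\left\{
\begin{array}{ll}
\partial_tu\ge\lambda(\nabla u)&\text{where }u<h^+,\\
\partial_tu\le\lambda(\nabla u)&\text{where }u>h^-,\\
h^-\le u\le h^+,\quad u(0,\cdot)=g.
\end{array}
\right.
\end{equation}
Without obstacles it reduces to $\partial_tu=\lambda(\nabla u)$. It has a unique Lipschitz viscosity solution $u$, see Theorem \ref{T:visc}.

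\begin{theorem}\label{T:main}
Assume \textbf{\textup{(H$\Gamma$)}} and \textbf{\textup{(H$\Phi$)}}. For $\varepsilon\in(0,1/2)$, let $\eta$ solve \eqref{SDE} with obstacles $b^\pm=\lfloor\varepsilon^{-1}h^\pm(\varepsilon\,\cdot)\rfloor$ and a deterministic initial condition, and define $u^\varepsilon$ by \eqref{ueps}. For all $S,\beta>0$ there is $C$, depending only on the model and on $K,S,\beta$, such that with probability at least $1-C\varepsilon^\beta$
\[
\sup_{t\le S,\ |y|\le S}|u^\varepsilon(t,y)-u(t,y)|\le\sup_{|y|\le C}|u^\varepsilon(0,y)-g(y)|+C\varepsilon^{1/4}|\log\varepsilon|.
\]
In particular, if $u^\varepsilon(0,\cdot)\to g$ locally uniformly, then $u^\varepsilon\to u$ locally uniformly, in probability and almost surely along $\varepsilon=1/n$.
\end{theorem}

\begin{proof}
The substitution $u\mapsto\varepsilon^{-1}u(\varepsilon\,\cdot,\varepsilon\,\cdot)$, applied also to $g$ and $h^\pm$, preserves \eqref{HJ}, admissibility and the constant $K$. We therefore work in microscopic variables and keep the same names. Let
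\[
T=\lceil S/\varepsilon\rceil+1,\qquad\Delta=\max_{B(0,(1+c_0)T)}|\eta_0-g|.
\]
We may assume $T$ large. We show that, with probability at least $1-CT^{-\beta}$,
\begin{equation}\label{goal}
\eta_t(x)\le u(t,x)+\Delta+CT^{3/4}\log T,\qquad t\le T,\ x\in B(0,T).
\end{equation}
Set $\tau=\lceil T^{1/2}\log^2T\rceil$, $\rho=T^{3/4}\log T$, $R=c_0\tau$ and $L=K+M$.

\smallskip
\emph{Step 1: regularization.} Extend $u$ by $u(t,y)=g(y)+Mt$ for $t<0$. It is then $L$-Lipschitz on $\R^{1+d}$. Define
\begin{equation}\label{infconv}
\varphi(t,x)=\min_{(s,z)}\Big\{u(s,z)+\frac{|t-s|^2+|x-z|^2}{2\rho}\Big\},
\end{equation}
so that $u-L^2\rho/2\le\varphi\le u$. For each $(t,x)$ choose a minimizer $(s,z)$, and set $\kappa=(t-s)/\rho$, $p=(x-z)/\rho$. Using $(s,z)$ as a competitor at $(t',y)$ we get
\begin{equation}\label{semiconc}
\varphi(t',y)\le\varphi(t,x)+\kappa(t'-t)+p\cdot(y-x)+\frac{|t'-t|^2+|y-x|^2}{2\rho}.
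\end{equation}
The vector $(\kappa,p)$ belongs to the subdifferential $D^-u(s,z)$. Hence $|p|\le K$, and $p\in P$ because $u(s,\cdot)$ is admissible. If $s\le0$, testing with earlier times gives $\kappa\ge M\ge\lambda(p)$. In view of \eqref{HJ}, in all cases
\begin{equation}\label{alt}
u(s,z)=h^+(z)\qquad\text{or}\qquad\kappa\ge\lambda(p).
\end{equation}

\smallskip
\emph{Step 2: freezing the slope.} Let $t_k=k\tau$, $\bar k=\lfloor T/\tau\rfloor$ and $B_k=B(0,T+(\bar k-k)R)$. For $k\le\bar k$ and $x\in B_0$, let $p_{k,x}$ be the deterministic slope that Step 1 attaches to $(t_{k+1},x)$. Let $\zeta^{k,x}$ be the free solution which starts at time $t_k$ from $\pi^{p_{k,x}}(\cdot-x)$. Denote by $\Omega_T$ the event that, for all these $k$ and $x$, the event $G(x,t_k,\tau)$ occurs and
\begin{equation}\label{good}
J_x(t_k,t_{k+1})\le3A\tau,\qquad|\zeta^{k,x}_{t_{k+1}}(x)-\tau\lambda(p_{k,x})|\le C\sqrt\tau\log^2T.
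\end{equation}
There are at most $CT^{d+1}$ pairs $(k,x)$. The first inequality fails with probability at most $\exp(-\tau)$, by the exponential Chebyshev inequality. From \eqref{G}, and \eqref{plane} with $s=(\beta+d+1)\log T$, we obtain $\P(\Omega_T)\ge1-CT^{-\beta}$.

\smallskip
\emph{Step 3: comparison on each interval.} We claim that, on $\Omega_T$ and for a suitable constant $C_1$,
\begin{equation}\label{ind}
\eta_{t_k}\le\varphi(t_k,\cdot)+\delta_k\ \text{ on }B_k,\qquad\delta_k:=\Delta+(L^2+1)\rho+kC_1\Big(\frac{\tau^2}\rho+\sqrt\tau\log^2T\Big).
\end{equation}
This is true for $k=0$. Assume it for some $k<\bar k$. Let $x\in B_{k+1}$, and let $s,z,\kappa,p$ be attached to $(t_{k+1},x)$. If $u(s,z)=h^+(z)$, then
\[
\eta_{t_{k+1}}(x)\le h^+(x)\le h^+(z)+K^2\rho\le\varphi(t_{k+1},x)+K^2\rho,
\]
which is the desired bound. Otherwise $\kappa\ge\lambda(p)$ by \eqref{alt}. Put
\[
a=\varphi(t_{k+1},x)-\kappa\tau+\frac{\tau^2+dR^2}{2\rho}+\delta_k,\qquad\zeta=\lceil a\rceil+\zeta^{k,x}.
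\]
By \eqref{semiconc},
\begin{equation}\label{above}
\zeta_{t_k}(y)\ge\lfloor a+p\cdot(y-x)\rfloor\ge\lfloor\varphi(t_k,y)+\delta_k\rfloor,\qquad y\in B(x,R).
\end{equation}
Since $B(x,R)\subset B_k$, this gives $\zeta_{t_k}\ge\eta_{t_k}$ on $B(x,R)$. It also gives $\zeta_{t_k}\ge h^-+\rho-1$ there. For large $T$ we have $3mA\tau\le\rho-1$, so by \eqref{jumps} and \eqref{good} the solution $\zeta$ stays above $b^-$ on $B(x,R)$ up to time $t_{k+1}$. Lemma \ref{L:comp} and \eqref{good} yield
\[
\eta_{t_{k+1}}(x)\le\zeta_{t_{k+1}}(x)\le a+1+\tau\lambda(p)+C\sqrt\tau\log^2T\le\varphi(t_{k+1},x)+\delta_{k+1}.
\]
This proves \eqref{ind}.

\smallskip
\emph{Step 4: conclusion.} By the choice of $\tau$ and $\rho$,
\[
\delta_{\bar k}-\Delta\le C\Big(\rho+\frac{T\tau}\rho+\frac{T\log^2T}{\sqrt\tau}\Big)\le CT^{3/4}\log T.
\]
On $\Omega_T$, both $\eta(x)$ and $u(\cdot,x)$ move by at most $C\tau$ between two times of the grid. Since $\varphi\le u$, we obtain \eqref{goal}.

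The lower bound is symmetric. One extends $u$ by $g-Mt$ for $t<0$ and replaces \eqref{infconv} by the sup-convolution. Then \eqref{alt} becomes $u(s,z)=h^-(z)$ or $\kappa\le\lambda(p)$. The last two terms of $a$ change sign, one takes $\zeta=\lfloor a\rfloor+\zeta^{k,x}$, and the second statement of Lemma \ref{L:comp} applies. Almost sure convergence follows from the Borel--Cantelli lemma with $\beta=2$.
\end{proof}

\begin{remark}
By conditioning, the theorem covers random initial data independent of $N$. Suppose in particular that $\eta_0(0)=0$ and that the nearest neighbour increments of $\eta_0$ are bounded, stationary and ergodic under translations, with mean slope $p$. Suppose also that their law is invariant for the free dynamics. The ergodic theorem gives $u^\varepsilon(0,y)\to p\cdot y$ locally uniformly. Hence $\eta_t(0)/t\to\lambda(p)$ in probability, and in $L^1$ by \eqref{jumps}. Since $\E\eta_t(0)=t\,\E\eta_1(0)$, every such stationary state of slope $p$ has velocity $\lambda(p)$.
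\end{remark}

\begin{remark}
For independent columns ($E=\emptyset$, $\Phi_w(\eta)=\eta+1_{\{0\}}$) the error at a point is of order $\varepsilon^{1/2}$, so no general estimate can have an exponent larger than $1/2$. We do not know whether $1/4$ is optimal.
\end{remark}

\section{The mixing problem for biased monotone surfaces}

\subsection{Formulation of the problem}
Let $D=d+1\ge2$ and $q\in(0,1)$. A \emph{partition} is a finite set $\xi\subset\N^D$ of cells such that $z\in\xi$ and $0\le z'\le z$ imply $z'\in\xi$. Its boundary is a monotone surface. In the \emph{unboxed chain} each cell is added at rate $q$ and deleted at rate $1$, whenever the result is a partition. The total rate of additions is at most $1+D|\xi|$, so the chain does not explode. In the \emph{boxed chain} only cells of $\{0,\dots,n-1\}^D$ are used. The opposite bias reduces to this one by taking complements in the cube.

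The boxed chain is reversible for $\mu_n(\xi)\propto q^{|\xi|}$. Let $d_n(t)$ be the largest total variation distance between its law at time $t$ and $\mu_n$, over all initial states. The mixing time is
\[
T_n(\delta)=\inf\{t:d_n(t)\le\delta\},\qquad\delta\in(0,1).
\]

To write the boxed chain in the form \eqref{SDE}, set $\eta(x)=|\{k:(x,k)\in\xi\}|$ for $x\in\N^d$, and $\eta(x)=n$ for the other $x\in\Z^d$. This is the first model of Remark \ref{R:ex}, with $E=\{e_1,\dots,e_d\}$, $\gamma=0$, $\nu(+)=q$, $\nu(-)=1$ and $r=m=1$. Thus $P=(-\infty,0]^d$. The obstacles are $b^\pm=nh^\pm(\cdot/n)$, where
\[
h^-=1-1_O,\qquad h^+=1-1_F,\qquad O=[0,\infty)^d,\qquad F=O\setminus[0,1)^d.
\]
They are discontinuous, and we approximate them from below by the admissible functions
\[
h^-_K=1\wedge K\dist(\cdot,O),\qquad h^+_K=1\wedge K\dist(\cdot,F).
\]
Let $u_K$ solve \eqref{HJ} with obstacles $h^\pm_K$ and $g=h^+_K$. In this section we set
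\begin{equation}\label{tstar}
u=\sup_Ku_K,\qquad t_*=\inf\{t\ge0:u(t,0)=0\}.
\end{equation}
By Theorem \ref{T:visc}, $u$ is lower semicontinuous, nonincreasing in $y$ and $M$-Lipschitz in $t$. It satisfies $h^-\le u\le h^+=u(0,\cdot)$ and the first line of \eqref{HJ}.

\subsection{Solution of the problem: the hydrodynamic approach}
We first show that a partition disappears in a time proportional to its diameter. Exponential weights were used for this purpose in \cite{GPR}. Applying them after a long fixed time, instead of a single move, removes the restriction on $q$. For a cell $z$ we write $|z|_1=\sum_iz_i$.

\begin{proposition}\label{P:erode}
There is $C$ with the following properties. Let $(\xi_t)$ be the boxed or the unboxed chain, with $\xi_0\subset\{|z|_1\le R\}$ and $R\ge1$. Then $\E|\xi_t|\le C$ for some integer $t\le CR$. Moreover, the hitting time $H$ of the empty partition satisfies $\P(H>CR+s)\to0$ as $s\to\infty$, uniformly in $n$, $R$ and $\xi_0$.
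\end{proposition}

\begin{proof}
Run all chains with the same clocks, attached to the cells. This coupling preserves inclusion, and it keeps a boxed chain inside the unboxed one. It is thus enough to treat the unboxed chain.

The number of partitions with $j$ cells is $\exp(o(j))$. Indeed, each cell satisfies $\prod_i(z_i+1)\le j$. Omitting a largest coordinate leaves a vector for which the corresponding product is at most $j^{1-1/D}$, and there are at most $j^{1-1/D}(1+\log j)^D$ such vectors. Two maximal cells cannot differ in one coordinate only. So there are at most $Dj^{1-1/D}(1+\log j)^D$ maximal cells. They lie in $\{0,\dots,j-1\}^D$ and determine the partition, which gives the count.

It follows that the unboxed chain, which is irreducible, has a reversible probability measure $\mu(\xi)\propto q^{|\xi|}$. For some $C_0,\theta>0$,
\begin{equation}\label{tail}
\mu(|\xi|>j)\le C_0e^{-2\theta j},\qquad j\ge0.
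\end{equation}

For $y\in\N^D$ let $\xi^y=\{z\in\N^D:y+z\in\xi\}$. Cells outside $y+\N^D$ can prevent an addition inside $y+\N^D$, but never a deletion. Hence $\xi_t^y$ is contained in an unboxed chain started from $\xi_0^y$.

Fix an integer $l\ge1$ and a cell $z$ with $|z|_1\ge l$. Choose cells $z=z^{(0)}\ge z^{(1)}\ge\dots\ge z^{(|z|_1)}=0$ with $|z^{(j)}|_1=|z|_1-j$. A partition containing $z-z^{(j)}$ has more than $j$ cells. We make two observations.
\begin{itemize}
\item[(i)] If $z^{(j)}\notin\xi_0$, then $\P(z\in\xi_t)\le C_0e^{-2\theta j}$ for all $t$. Indeed $\xi_0^{z^{(j)}}$ is empty, and the chain started from the empty partition is contained in a stationary one.
\item[(ii)] Let $\mathcal S=\{y\ge z^{(l)}:|y|_1=|z|_1+l\}$. There is an integer $S\ge1$, depending on $l$ but not on $z$, such that $\xi_0\cap\mathcal S=\emptyset$ implies $\P(z\in\xi_S)\le2C_0e^{-2\theta l}$. Indeed $\xi_0^{z^{(l)}}$ is then contained in $\{|\cdot|_1<2l\}$, and the chain started from this partition converges in law to $\mu$.
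\end{itemize}
If $z^{(l)}\notin\xi_0$, we use (i) with the largest possible $j$; then either $j=|z|_1$ or $z^{(j+1)}\in\xi_0$. If $z^{(l)}\in\xi_0$, we use (ii) or the trivial bound. By the Markov property,
\begin{align*}
\P(z\in\xi_{t+S})\le{}&C_0e^{-2\theta|z|_1}+\sum_{j=l}^{|z|_1-1}C_0e^{-2\theta j}\,\P(z^{(j+1)}\in\xi_t)\\
&+2C_0e^{-2\theta l}\,\P(z^{(l)}\in\xi_t)+\sum_{y\in\mathcal S}\P(y\in\xi_t).
\end{align*}
Set $V_k=\sup_ze^{\theta|z|_1}\P(z\in\xi_{kS})$. Bounding trivially the terms with $|z|_1<l$, we find
\[
V_{k+1}\le C_0+e^{\theta l}+V_k\Big(C_0e^\theta\sum_{j\ge l}e^{-\theta j}+2C_0e^{-\theta l}+(2l+1)^De^{-\theta l}\Big).
\]
Choose $l$ so that the bracket is at most $1/2$. Since $V_0\le e^{\theta R}$, we get $V_k\le C$, and hence $\E|\xi_{kS}|\le C$, for $k=\lceil\theta R/\log2\rceil$.

By Markov's inequality, $\xi_{kS}$ lies with probability as close to one as we wish in a fixed finite set of partitions. The assertion on $H$ follows from recurrence.
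\end{proof}

To use this proposition we must control the length $\eta_t(0)$ of the partition along an axis. The site $0$ lies on the discontinuity of the floor, so Theorem \ref{T:main} alone does not exclude a long thin spike there. We exclude it with comparison planes which are so steep near $\partial O$ that the walls play no role. This is possible because the constants in \eqref{plane} are uniform in $p$.

\begin{proposition}\label{P:axis}
For the boxed chain started from the full cube, $\eta_{nt}(0)/n\to u(t,0)$ in probability for every $t\ge0$.
\end{proposition}

\begin{proof}
By Lemma \ref{L:wp}, $\eta$ lies above the solution with obstacles $\lfloor nh_K^\pm(\cdot/n)\rfloor$ started from its ceiling. Theorem \ref{T:main} gives $\eta_{nt}(0)/n\ge u_K(t,0)-o(1)$ with probability tending to one, for each $K$. This proves the lower bound.

For the upper bound fix $\sigma>0$, and put
\[
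n'=(1+\sigma)n,\qquad\tau=\lceil n^{1/10}\rceil,\qquad\rho=n^{1/5},\qquad R=c_0\tau,\qquad U(s,z)=n'u\Big(\frac s{n'},\frac{z-\sqrt n\,\mathbf 1}{n'}\Big).
\]
Define $\varphi\ge0$ by \eqref{infconv}, with $U$ in place of $u$ and the minimum taken over $s\ge0$. The minimum is attained by lower semicontinuity. As before \eqref{semiconc} holds, and $p\in P$ since $U$ is nonincreasing in $z$.

Let $t_k=k\tau$. We work on the event of Step 2 of the proof of Theorem \ref{T:main}, written for $t_k\le nt$ and $x\in B(0,2n)$, with $\log n$ in place of $\log T$. Its probability tends to one. We claim that, for large $n$ and $t_k\le nt$,
\begin{equation}\label{ind2}
\eta_{t_k}\le\varphi(t_k,\cdot)+\delta_k\ \text{ on }\N^d,\qquad\delta_k:=(M^2+1)\rho+kC_1\Big(\frac{\tau^2}\rho+\sqrt\tau\log^2n\Big).
\end{equation}
Only the sites $x\in\{0,\dots,n-1\}^d$ matter, since $\eta$ vanishes on the rest of $\N^d$. For these sites
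\begin{equation}\label{far}
U(0,z)+\frac{|x-z|^2}{2\rho}\ge n,\qquad z\in\R^d,
\end{equation}
because either $U(0,z)=n'$ or $|x-z|\ge\sigma n$. As $U$ is $M$-Lipschitz in time, $\varphi(0,x)\ge n-M^2\rho/2$. This is \eqref{ind2} for $k=0$.

Assume \eqref{ind2} for $k$, and let $s,z,\kappa,p$ be attached to $(t_{k+1},x)$. If $U(s,z)=U(0,z)$, then \eqref{far} gives $\varphi(t_{k+1},x)\ge n\ge\eta_{t_{k+1}}(x)$. Otherwise $s>0$ and $U$ is strictly below its ceiling at $(s,z)$, so that $\kappa\ge\lambda(p)$. Moreover $U(s,z)<n'$, which forces $z\ge\sqrt n\,\mathbf 1$ because $u=1$ outside $O$. Therefore
\begin{equation}\label{steep}
x_i\le R\quad\Longrightarrow\quad p_i=\frac{x_i-z_i}\rho\le-n^{1/4}.
\end{equation}

Define $\zeta$ as in Step 3. By \eqref{above}, $\zeta_{t_k}\ge\eta_{t_k}$ and $\zeta_{t_k}\ge\rho-1$ on $B(x,R)\cap\N^d$. During $[t_k,t_{k+1}]$ each height in $B(x,R+1)$ moves by at most $3A\tau$. In view of \eqref{steep}, throughout this interval every $y\in B(x,R)\cap\N^d$ satisfies
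\begin{equation}\label{nowall}
\zeta(y)\ge0,\qquad\text{and}\qquad\zeta(y-e_i)>\zeta(y)\ \text{ whenever }y_i=0.
\end{equation}
Suppose that such a site $y$ becomes bad, in the sense of Lemma \ref{L:comp}. Just before, $\eta(y)=\zeta(y)$, and there are two cases.
\begin{itemize}
\item If $\eta(y)$ rises and $\zeta(y)$ does not, then $\eta(y-e_i)>\zeta(y)=\zeta(y-e_i)$ for some $i$. By \eqref{nowall}, $y-e_i\in\N^d$.
\item If $\zeta(y)$ falls and $\eta(y)$ does not, then by \eqref{nowall} $\eta(y)$ is not stopped by the floor. Hence $\eta(y+e_i)=\eta(y)>\zeta(y+e_i)$ for some $i$.
\end{itemize}
In both cases $y$ had a bad neighbour in $\N^d$. The backward construction in the proof of Lemma \ref{L:comp} therefore stays in $\N^d$, and gives $\eta_{t_{k+1}}(x)\le\zeta_{t_{k+1}}(x)$. The last computation of Step 3 proves \eqref{ind2} for $k+1$.

Now take $k=\lfloor nt/\tau\rfloor$, so that $\delta_k=o(n)$. Using $(t_k,\sqrt n\,\mathbf 1)$ as a competitor for $\varphi(t_k,0)$,
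\[
\eta_{nt}(0)\le U(t_k,\sqrt n\,\mathbf 1)+\frac{dn}{2\rho}+\delta_k+3A\tau=(1+\sigma)\,n\,u\Big(\frac t{1+\sigma},0\Big)+o(n).
\]
Since $u(\cdot,0)$ is continuous, we conclude by letting $\sigma\to0$.
\end{proof}

\begin{theorem}\label{T:cutoff}
For all $D\ge2$ and $q\in(0,1)$, the constant $t_*$ in \eqref{tstar} is positive and finite. For every $\delta\in(0,1)$,
\[
\lim_{n\to\infty}\frac{T_n(\delta)}n=t_*,\qquad|T_n(\delta)-T_n(1-\delta)|=O(\sqrt n\,\log n).
\]
\end{theorem}

\begin{proof}
Let $\xi_t$, with height function $\eta_t$, be the boxed chain started from the full cube. When it reaches the empty partition all the coupled boxed chains have met, so $d_n(t)\le\P(H>t)$. Moreover $\mu_n\le\mu/\mu(\{\emptyset\})$, so by \eqref{tail} the laws of $\eta(0)$ under $\mu_n$ are tight.

Proposition \ref{P:erode} with $R=Dn$ gives $d_n(Cn)\to0$ for some $C$. Hence $\eta_{Cn}(0)$ is tight, and $u(C,0)=0$ by Proposition \ref{P:axis}. Since $u(0,0)=1$ and $u(\cdot,0)$ is continuous, $0<t_*<\infty$ and $u(t_*,0)=0$.

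If $t<t_*$, then $\eta_{nt}(0)\to\infty$ in probability, so $d_n(nt)\to1$. At time $nt_*$ we have $\eta_{nt_*}(0)/n\to0$ in probability. The law of $\xi_t$ is invariant under permutations of the $D$ coordinates, so the same holds for its length along every axis. For each $\sigma>0$ we thus have $\xi_{nt_*}\subset\{|z|_1\le\sigma n\}$ with probability tending to one. Proposition \ref{P:erode} and the Markov property give $d_n(nt)\to0$ for all $t>t_*$. This proves the first assertion.

For the second, let $w_n=\sqrt n\log n$ and $L\ge1$. Let $s_n$ be the first integer time at which $\E\eta_{s_n}(0)\le2Lw_n$. For large $n$, Proposition \ref{P:erode} gives $1\le s_n\le Cn$. The obstacles coincide outside a cube of side $n$, so Lemma \ref{L:conc} yields
\[
\P(\eta_{s_n-1}(0)<Lw_n)\le6e^{-L/C},\qquad\P(\eta_{s_n}(0)>3Lw_n)\le6e^{-L/C}.
\]
The arguments of the previous paragraph now give
\[
\liminf_n d_n(s_n-1)\ge1-6e^{-L/C},\qquad\limsup_n d_n(s_n+CLw_n)\le6De^{-L/C}.
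\]
It remains to choose $L$ large in terms of $\delta$.
\end{proof}

\appendix
\section{Viscosity solutions with obstacles}

Let $\lambda:\R^d\to[-M,M]$ be Lipschitz. We write $(\kappa,p)\in D^-u(s,z)$ if
\[
u(t,y)\ge u(s,z)+\kappa(t-s)+p\cdot(y-z)-o(|t-s|+|y-z|),
\]
and we set $D^+u=-D^-(-u)$. The first line of \eqref{HJ}, in the viscosity sense, means that $\kappa\ge\lambda(p)$ whenever $s>0$, $u(s,z)<h^+(z)$ and $(\kappa,p)\in D^-u(s,z)$. The second line is read in the same way with $D^+u$. The following facts are standard, see \cite{CIL} for the methods. We indicate how the obstacles enter.

\begin{theorem}\label{T:visc}
Let $h^-\le g\le h^+$ be admissible and $K$-Lipschitz, infinite obstacles being allowed.
\begin{enumerate}
\item Problem \eqref{HJ} has a unique Lipschitz viscosity solution $u$, and $u$ is nondecreasing in $(h^-,g,h^+)$.
\item The function $u$ is $M$-Lipschitz in time, and each $u(t,\cdot)$ is admissible and $K$-Lipschitz.
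\item If a sequence of data, with arbitrary Lipschitz constants, increases to bounded limits, then the supremum of the solutions is lower semicontinuous and satisfies the first line of \eqref{HJ} with the limit ceiling.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $u,u'$ be solutions whose data are ordered, those of $u$ being the smaller. Wherever $u>u'$, the function $u$ is strictly above its floor and $u'$ is strictly below its ceiling. The usual doubling of variables therefore applies and gives $u\le u'$.

For existence, let $u^j$ solve $\partial_tu=\lambda(\nabla u)+j(h^--u)^+-j(u-h^+)^+$ with initial datum $g$. Comparison with space translates of $u^j$, and with $g\pm Mt$ followed by time translates, shows that $u^j$ has the properties in (2). Comparison with $h^\pm\pm M/j$ gives $h^--M/j\le u^j\le h^++M/j$. By stability, any locally uniform limit point solves \eqref{HJ}.

In (3), the suprema of the solutions and of the ceilings coincide with their lower relaxed limits, because the sequences are increasing and consist of continuous functions. The assertion is then the stability of supersolutions under such limits, see \cite[Section 6]{CIL}.
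\end{proof}

\end{document}
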